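\documentclass[11pt]{amsart}\usepackage{amsmath,amssymb,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\PSH}{{\rm PSH}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\bv}{\mathbf v}

\subjclass[2020]{32W20, 32U05, 32Q20, 35B44}
\keywords{Complex Monge-Amp\`ere equations, mean field equations, a priori estimates, blow-up, uniqueness, stability threshold}

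\begin{document}

\title[Critical parameters of mean field equations]{On the critical parameters of complex Monge-Amp\`ere mean field equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on any compact K\"ahler manifold, the first parameter at which solutions of the complex Monge-Amp\`ere mean field equation blow up is the $\delta$-invariant of the K\"ahler class. This yields a characterization of the range in which the solution is unique and nondegenerate. For larger parameters, blow-up with bounded energy occurs only at the stability threshold of the concentration set, which generalizes the values $8\pi m$ of dimension one. We deduce an existence theorem beyond $\delta$; on polarized abelian varieties it covers all but countably many parameters.
\end{abstract}

\maketitle

\section{Introduction}

K\"ahler-Einstein metrics of positive curvature, Aubin's continuity path and the mean field equation on a Riemann surface are governed by a single equation. On a compact connected K\"ahler manifold $(X,\omega)$ of dimension $n$ and volume $V=\int_X\omega^n$, it reads
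\begin{equation}\label{eq: MF}
V^{-1}(\omega+dd^c\varphi)^n=\frac{e^{-\gamma\varphi}\mu_0}{\int_Xe^{-\gamma\varphi}d\mu_0},\qquad \sup_X\varphi=0 .
\end{equation}
Here $\gamma\ge0$ is a parameter, $\mu_0=f\omega^n$ is a probability measure with $f>0$ smooth, and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. By a solution we mean a bounded $\omega$-plurisubharmonic one; it is then smooth \cite{ST11}.

In higher dimensions, the set of all solutions is understood in two situations. If $\Ric\mu_0\ge\gamma\omega>0$, which forces $X$ to be Fano, the problem is convex and solutions are unique up to automorphisms \cite{BM87}, \cite{Bern15a}. If $\gamma$ is small, all solutions are bounded by Ko{\l}odziej's estimate \cite{Kol98}, and Lu and Phung \cite{LP25} proved that there is only one; see \cite{DZZ26} for big classes. Lu and Phung ask for the critical value of the parameter. Outside these situations, K.~Zhang \cite{Zha24} and Darvas and Zhang \cite{DZ26} showed that there is an energy minimizing solution whenever $\gamma$ is smaller than the stability threshold of \cite{FO18}, \cite{BlJ20},
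\[
\delta=\inf_E\frac{A(E)}{S(E)},\qquad S(E)=V^{-1}\int_0^\infty\vol(\pi^*[\omega]-tE)\,dt .
\]
The infimum runs over prime divisors $E$ on smooth modifications $\pi:Y\to X$, and $A(E)=1+\ord_EK_{Y/X}$. In the absence of convexity, however, the variational method gives no bound on the other solutions. Our first result controls all of them, in the optimal range.

\begin{theorem}\label{thm: first}
For any $(X,\omega)$ and $f$ as above, the following hold.
\begin{enumerate}
\item If $\Gamma<\delta$, the solutions of \eqref{eq: MF} with $\gamma\in[0,\Gamma]$ form a bounded subset of $C^k(X)$, for every $k$.
\item There are solutions $\varphi_j$, with parameters $\gamma_j\to\delta$, such that $\|\varphi_j\|_\infty\to+\infty$.
\end{enumerate}
\end{theorem}

The first blow-up value therefore depends only on the K\"ahler class. In the convex situation, a Fano manifold with $\Ric\mu_0=\omega$ and $\gamma\le1$, this corresponds to the formula $\min(1,\delta)$ for the existence time of Aubin's path \cite{BBJ21}, \cite{CRZ19}.

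We can now address the question of Lu and Phung for smooth densities. For a solution $\varphi$, let $\lambda_1(\varphi)$ be the first positive eigenvalue of $-{\rm tr}_{\omega+dd^c\varphi}\,dd^c$, and call $\varphi$ nondegenerate if $\gamma$ is not a positive eigenvalue of this operator. Let $\gamma_0$ be the supremum of all $\Gamma$ such that, for each $\gamma\in[0,\Gamma)$, equation \eqref{eq: MF} has exactly one solution and this solution is nondegenerate. Let $\gamma_*\le+\infty$ be the infimum of all $\gamma$ for which some solution has $\lambda_1(\varphi)\le\gamma$.

\begin{corollary}\label{cor: unique}
We have $\gamma_0=\min(\delta,\gamma_*)$. If $\Ric\mu_0\ge\kappa\omega$ with $0<\kappa<\delta$, then $\gamma_0>\kappa$. In particular, a Fano manifold with $\Ric\mu_0=\omega$ is uniformly K-stable if and only if $\gamma_0>1$.
\end{corollary}

The number $\gamma_*$ is not explicit, and it cannot be omitted: for constant $f$ it is at most $\lambda_1(0)$, which can be arbitrarily small on a Riemann surface of given area.

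When $n=1$, equation \eqref{eq: MF} is the classical mean field equation with parameter $\rho=4\pi\gamma V$, and $\gamma=\delta$ means $\rho=8\pi$. By the work of Brezis-Merle \cite{BrM91}, Li-Shafrir \cite{LS94} and Li \cite{Li99}, unbounded solutions concentrate on a finite set $Z$, and $\rho$ tends to $8\pi\,\#Z$. To extend this law, we attach to each nonempty analytic set $Z\subset X$ a threshold $\delta_Z\in[\delta,+\infty]$, depending only on $X$, $[\omega]$ and $Z$ (Definition \ref{def: delta}). For irreducible $Z$ it is the local threshold of Abban and Zhuang \cite{AZ22}, namely the infimum of $A(E)/S(E)$ over the divisors with $\pi(E)\supset Z$. For reducible $Z$ it involves several divisors at once, and on a curve $\delta_Z=2\,\#Z/V$. We let $\Sigma$ be the set of all finite values $\delta_Z$. Recall that solutions of \eqref{eq: MF} are the critical points of the Ding functional
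\[
D_\gamma(u)=-\gamma\cE(u)-\log\int_Xe^{-\gamma u}d\mu_0,
\]
where $\cE$ is the Monge-Amp\`ere energy.

\begin{theorem}\label{thm: blowup}
Let $\varphi_j$ be solutions of \eqref{eq: MF} with parameters $\gamma_j\to\gamma<+\infty$, such that $\|\varphi_j\|_\infty\to+\infty$ and $V^{-1}(\omega+dd^c\varphi_j)^n$ converges weakly to $\nu$. Let $Z$ be the Zariski closure of $\supp\nu$. Then $Z\ne X$, $\delta_Z\le\gamma$, and $D_{\gamma_j}(\varphi_j)$ is bounded from above. Unless $D_{\gamma_j}(\varphi_j)\to-\infty$, we have
\[
\gamma=\delta_Z .
\]
If $X$ is projective and $[\omega]$ is the class of an $\mathbb R$-divisor, then $\Sigma$ is countable.
\end{theorem}

For $n=1$ the equality holds with no hypothesis on the energy \cite{Li99}. We do not know whether this is so for $n\ge2$.

The statement above is nevertheless enough to solve \eqref{eq: MF} beyond $\delta$, where $D_\gamma$ is unbounded from below. In the space $\cP(X)$ of probability measures with the weak topology, consider
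\[
\cB_\gamma=\{\nu\in\cP(X)\;:\;\nu\text{ is supported on an analytic set $Z$ with }\delta_Z\le\gamma\}.
\]
This set turns out to be compact.

\begin{theorem}\label{thm: existence}
Let $\gamma>0$, $\gamma\notin\Sigma$. Assume that $\cB_\gamma$ is empty, or that it has a neighborhood in which it is not contractible. Then \eqref{eq: MF} has a solution for every $f$.
\end{theorem}

\begin{corollary}\label{cor: examples}
Equation \eqref{eq: MF} has a solution for every $f$ in the following cases.
\begin{enumerate}
\item $X$ is an abelian variety, $[\omega]$ is the class of an $\mathbb R$-divisor, and $\gamma$ lies outside the countable set $\Sigma$.
\item $X=\mathbb P^n$, $[\omega]=c_1(\mathcal O(1))$, $\gamma\neq n+1$, and
\[
\gamma<\gamma_2:=\frac{n(n+1)}{n+1-\left(1+\frac12+\dots+\frac1{n+1}\right)} .
\]
The two smallest elements of $\Sigma$ are then $n+1$ and $\gamma_2$.
\end{enumerate}
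\end{corollary}

On a curve, $\cB_\gamma$ is a space of formal barycenters, and Theorem \ref{thm: existence} becomes the existence theorem of Djadli \cite{Dja08}, which followed \cite{DJLW99}, \cite{Lin00}, \cite{CL03}. In higher dimensions some hypothesis is necessary, since Aubin's equation on a K-unstable Fano manifold has no solution for $\delta<\gamma\le1$. For the related Dirichlet problem we refer to \cite{BB22}, \cite{LP25}, and to the recent proofs of uniqueness on the ball in \cite{DWZ26}, \cite{CM26}.

\medskip

The main new ingredient is a substitute for the convexity of $D_\gamma$ which requires no curvature assumption. It is proved in Section \ref{sect: energy}, and it bounds all critical values of $D_\gamma$ from above. We prove Theorem \ref{thm: blowup} in Section \ref{sect: blowup}, Theorem \ref{thm: first} and Corollary \ref{cor: unique} in Section \ref{sect: unique}, and the existence results in Section \ref{sect: existence}.

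\section{An energy estimate on compact K\"ahler manifolds}\label{sect: energy}

We let $\PSH(X,\omega)$ be the set of $\omega$-plurisubharmonic ($\omega$-psh) functions, and we give $\cC=\PSH(X,\omega)\cap C^0(X)$ the uniform topology. We write $\MA(u)=V^{-1}(\omega+dd^cu)^n$, in the non-pluripolar sense if $u$ is unbounded, and
\[
\mu_{\gamma,u}=\frac{e^{-\gamma u}\mu_0}{\int_Xe^{-\gamma u}d\mu_0}.
\]
The energy $\cE$ is the primitive of $\MA$ with $\cE(0)=0$. It is increasing and concave, so that
\begin{equation}\label{eq: concave}
\cE(v)-\cE(u)\le\int_X(v-u)\,\MA(u),\qquad u,v\in\cC .
\end{equation}

Any $u_0,u_1\in\cC$ are joined by a geodesic $(u_t)_{t\in[0,1]}$ in $\cC$; see \cite{Che00}, \cite{Bern15a}, \cite{GZ17}. The function $(t,x)\mapsto u_{{\rm Re}\,t}(x)$ is $\omega$-psh, $\cE(u_t)$ is affine, and $\|u_t-u_s\|_\infty\le|t-s|\,\|u_1-u_0\|_\infty$. Moreover, $u_t$ depends continuously on the endpoints.

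We also use two standard consequences of the uniform Skoda inequality \cite{GZ17}.
\begin{enumerate}
\item[(S1)] There is $\alpha>0$ such that $\int_Xe^{-\alpha u}d\mu_0$ is uniformly bounded for $u\in\PSH(X,\omega)$ with $\sup_Xu=0$.
\item[(S2)] For all $p,T>0$, the integral $\int_Xe^{-pu}d\mu_0$ is uniformly bounded for $u\in\PSH(X,\omega)$ with $\sup_Xu=0$ and $\cE(u)\ge-T$.
\end{enumerate}
By (S2) and \cite{Kol98}, finite energy solutions of \eqref{eq: MF} are bounded, and bounds on $\gamma$ and $-\cE(\varphi)$ give a bound on $\|\varphi\|_\infty$. The estimates of Aubin-Yau and Evans-Krylov then bound $\varphi$ in every $C^k$.

\begin{lemma}[Berndtsson's convexity theorem]\label{lem: Berndtsson}
Let $\Omega\Subset\Omega'\subset\mathbb C^n$ be domains, with $\Omega$ pseudoconvex. Let $\Phi_t(z)$ be continuous on $[0,1]\times\Omega'$, and assume that $\Phi_{{\rm Re}\,t}(z)$ is psh in $(t,z)$. If $\xi\neq0$ is a continuous linear form on $\mathcal O(\Omega)\cap L^2(\Omega)$, then
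\[
t\mapsto\log\sup\left\{|\xi(h)|^2\;:\;\int_\Omega|h|^2e^{-\Phi_t}dV\le1\right\}
\]
is convex on $[0,1]$.
\end{lemma}

Here $dV$ is Lebesgue measure. For smooth weights this follows from \cite[Theorem 1.1]{Bern09}, and the general case follows by convolution. Dual norms were used in this way in \cite{Bern15b}, \cite{BL16}.

We shall apply the lemma to the members of a partition of unity, whose curvature compensates for that of $\mu_0$. Fix $\Gamma>0$; from now on all parameters lie in $(0,\Gamma)$. Let $d$ and $dy$ be the Riemannian distance and volume of $\omega$, and for $r>0$ put
\[
q_y(x)=r^{-2}d(x,y)^2,\qquad \Omega_y=\{q_y<2\},\qquad N(x)=\int_X(1-q_y(x))_+\,dy .
\]
If $J(x,\cdot)$ is the Jacobian of $\exp_x$, then for small $r$
\[
r^{-2n}N(x)=\int_{\{\zeta\in T_xX:\,|\zeta|<1\}}(1-|\zeta|^2)J(x,r\zeta)\,d\zeta .
\]
This function is smooth, and it tends to a positive constant in $C^2$ as $r\to0$. On the other hand $dd^cq_y\ge cr^{-2}\omega$ near $\overline{\Omega}_y$, with $c>0$ independent of $r$ and $y$. We can therefore fix $r$ so small that each $\Omega_y$ is a pseudoconvex domain, relatively compact in a chart, and
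\begin{equation}\label{eq: curvature}
\tfrac13dd^cq_y+dd^c\log N+\Ric\mu_0\ge\Gamma\omega\quad\text{near }\overline\Omega_y .
\end{equation}

Next, cover $X$ by finitely many coordinate balls $U_a$ of diameter at most $r/4$, each relatively compact in its chart. Choose smooth functions $g_a$ near $\overline U_a$ with $dd^cg_a\ge\Gamma\omega$, and a partition of unity $(\eta_a)$ with $\supp\eta_a\subset U_a$.

\begin{definition}
For $w\in C^0(X)$ we set $B_w=\sum_a\eta_aK_{a,w}$, where
\[
K_{a,w}(x)=\sup\left\{|h(x)|^2\;:\;h\in\mathcal O(U_a),\ \int_{U_a}|h|^2e^{-w-g_a}dV\le1\right\}.
\]
For $u\in\cC$ and $\nu\in\cP(X)$ we set
\[
D_\gamma(u;\nu)=-\gamma\cE(u)+\log\int_XB_{\gamma u}\,d\nu .
\]
\end{definition}

The function $B_w$ is continuous and positive, it increases with $w$, and $B_{w+c}=e^cB_w$ for constants $c$. Hence $D_\gamma(u;\nu)$ is continuous in $(\gamma,\nu)$ and is unchanged when a constant is added to $u$. By Lemma \ref{lem: Berndtsson} and H\"older's inequality, $D_\gamma(\cdot\,;\nu)$ is convex along geodesics. Taking $h$ constant gives
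\begin{equation}\label{eq: D below}
D_\gamma(u)\le D_\gamma(u;\nu)+C
\end{equation}
for a uniform constant $C$. The main result of this section is the following.

\begin{theorem}\label{thm: key}
There is a constant $C$, depending only on $X,\omega,f,\Gamma$, such that every geodesic $(u_t)$ in $\cC$ satisfies
\begin{equation}\label{eq: key}
D_\gamma(u_t)\le tD_\gamma(u_1)+(1-t)\bigl(D_\gamma(u_0;\mu_{\gamma,u_1})+C\bigr).
\end{equation}
If $\varphi$ solves \eqref{eq: MF}, then
\begin{equation}\label{eq: master}
D_\gamma(\varphi)\le D_\gamma(u;\MA(\varphi))+C,\qquad\forall u\in\cC .
\end{equation}
In particular, $D_\gamma(\varphi)\le C+\log\sup_XB_0$.
\end{theorem}

\begin{proof}
Adding a multiple of $t$ to $u_t$, we may assume that $\mu:=\mu_{\gamma,u_1}=e^{-\gamma u_1}\mu_0$. Put $b=\int_XB_{\gamma u_0}d\mu$ and
\[
\rho_{y,t}=N^{-1}(2-t-q_y)_+ .
\]
At every point of $X$ we have
\begin{equation}\label{eq: partition}
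\int_X\rho_{y,1}\,dy=1,\qquad\int_X\rho_{y,t}\,dy\le1+C_1(1-t).
\end{equation}

The functions $\theta_k(s)=k^{-1}\log(1+e^{ks})$, $k\ge1$, converge uniformly to $s_+$ from above. They are log-concave, and $\theta_k'/\theta_k\ge1/3$ on $(-\infty,2]$. Hence $-\log\theta_k(2-{\rm Re}\,t-q_y)-q_y/3$ is psh in $(t,x)$ for $x$ near $\overline\Omega_y$. By \eqref{eq: curvature}, Lemma \ref{lem: Berndtsson} applies to the norms
\[
\|h\|_t^2=\int_{\Omega_y}|h|^2e^{-\gamma u_t}\,N^{-1}\theta_k(2-t-q_y)\,d\mu_0 .
\]
We apply it to the linear form
\[
\xi(h)=\int_{\Omega_y}h\,\rho_{y,1}\,d\mu,\qquad p_y:=\xi(1)>0 .
\]
The Cauchy-Schwarz inequality gives
\[
|\xi(h)|^2\le p_y\int_{\Omega_y}|h|^2\rho_{y,1}\,d\mu\le p_y\|h\|_1^2 .
\]
If $q_y(x)\le1$ and $\eta_a(x)>0$, then $U_a\subset\{q_y\le25/16\}$, and $\rho_{y,0}$ is uniformly positive on this set. Thus $|h(x)|^2\le C_2B_{\gamma u_0}(x)\|h\|_0^2$ on the support of $\rho_{y,1}$, and
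\[
|\xi(h)|^2\le C_3\,b\,p_y\|h\|_0^2 .
\]
By convexity, $|\xi(h)|^2\le(C_3b)^{1-t}p_y\|h\|_t^2$. Taking $h=1$ and letting $k\to+\infty$, we obtain
\[
p_y\le(C_3b)^{1-t}\int_Xe^{-\gamma u_t}\rho_{y,t}\,d\mu_0 .
\]
We integrate in $y$ and use \eqref{eq: partition}. This yields
\[
-\log\int_Xe^{-\gamma u_t}d\mu_0\le(1-t)(\log b+C),
\]
which is \eqref{eq: key} because $\cE(u_t)$ is affine.

Now let $\varphi$ be a solution, and take $u_0=u$, $u_1=\varphi$. Since $\|u_t-\varphi\|_\infty=O(1-t)$ and $\mu_{\gamma,\varphi}=\MA(\varphi)$, we have
\[
D_\gamma(u_t)-D_\gamma(\varphi)=\gamma\left(\int_X(u_t-\varphi)\,\MA(\varphi)-\cE(u_t)+\cE(\varphi)\right)+O((1-t)^2).
\]
The term in parentheses is nonnegative by \eqref{eq: concave}. We insert this in \eqref{eq: key}, divide by $1-t$, and let $t\to1$ to get \eqref{eq: master}. The last assertion is the case $u=0$.
\end{proof}

\section{Stability thresholds and blow-up}\label{sect: blowup}

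A divisorial valuation is a multiple $v=b\ord_E$, $b>0$, where $E$ is a prime divisor on a composition $\pi:Y\to X$ of blow-ups with smooth centers. Its center is $\pi(E)$, and we set $A(v)=bA(E)$, $S(v)=bS(E)$. For $\psi\in\PSH(X,\omega)$, the number $\ord_E(\psi)$ is the generic Lelong number of $\pi^*\psi$ along $E$, normalized so that $\ord_E(\log|h|^2)=\ord_E(h)$ for holomorphic $h$.

Let $\sigma_E$ be a section defining $E$, measured in a smooth metric. By compactness of quasi-psh functions, there is a constant $C_E$ such that
\begin{equation}\label{eq: Schwarz}
\pi^*\psi\le\ord_E(\psi)\log\|\sigma_E\|^2+C_E,\qquad\forall\psi\in\PSH(X,\omega),\ \psi\le0 .
\end{equation}
It follows that $v$ is upper semicontinuous for the $L^1$ topology and, by (S1), that
\begin{equation}\label{eq: alpha}
0\le\alpha\,v(\psi)\le A(v).
\end{equation}

\begin{definition}[The thresholds $\delta_Z$]\label{def: delta}
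Let $\bv=(v_1,\dots,v_l)$ be a nonempty family of divisorial valuations. For $\gamma>0$ and $s\in\mathbb R$ we set
\[
\mathcal S_{\gamma,\bv}(s)=\{\psi\in\PSH(X,\omega)\;:\;\psi\le0,\ A(v_i)-\gamma v_i(\psi)\le s\ \text{for all }i\},
\]
\[
\vol_{\gamma,\bv}(s)=\sup_{\psi\in\mathcal S_{\gamma,\bv}(s)}\int_X\MA(\psi),\qquad\beta_\gamma(\bv)=\int_{\mathbb R}s\,d\vol_{\gamma,\bv}(s),
\]
the supremum of the empty set being $0$. For a nonempty set $Z\subset X$ we define
\[
\delta_Z=\inf\{\gamma>0\;:\;\beta_\gamma(\bv)<0\text{ for some $\bv$ whose centers cover }Z\}.
\]
\end{definition}

The function $\vol_{\gamma,\bv}$ is nondecreasing, equals $1$ for large $s$, and vanishes for very negative $s$ by \eqref{eq: alpha}. Thus it is a distribution function, and $\beta_\gamma(\bv)$ is its mean. If $v_i=b_i\ord_{E_i}$ with distinct $E_i$, then by \cite{BEGZ10}
\begin{equation}\label{eq: vol}
\vol_{\gamma,\bv}(s)=V^{-1}\vol\Bigl(\pi^*[\omega]-\gamma^{-1}\sum_i\bigl(A(E_i)-s/b_i\bigr)_+E_i\Bigr).
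\end{equation}
If a divisor is repeated, one keeps its largest coefficient. Invariants of finite families of valuations of this kind appear in the work of Boucksom and Jonsson \cite{BoJ23}.

For a single valuation, $\beta_\gamma(v)=A(v)-\gamma S(v)$. In general $\beta_\gamma(\bv)$ is nonincreasing in $\gamma$, and it can only increase when a valuation is added to $\bv$. Consequently $\inf_Z\delta_Z=\delta$, and for irreducible $Z$ we recover the local threshold described in the introduction. The number $\delta_Z$ increases with $Z$ and depends only on its Zariski closure. It is infinite if $Z$ is Zariski dense.

\begin{example}\label{ex: curve}
Let $n=1$, $Z=\{x_1,\dots,x_l\}$, $v_i=b_i\ord_{x_i}$ and $e=\gamma V$. Then $\vol_{\gamma,\bv}(s)=\bigl(1-e^{-1}\sum_i(1-s/b_i)_+\bigr)_+$, and
\[
2e\,\beta_\gamma(\bv)=\sum_ib_i-\frac{(e-l)_+^2}{\sum_ib_i^{-1}} .
\]
Since $\sum b_i\sum b_i^{-1}\ge l^2$, with equality for equal $b_i$, we get $\delta_Z=2l/V$. Thus $\cB_\gamma$ consists of the measures supported on at most $\gamma V/2$ points.
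\end{example}

We compare volumes and energies by means of contact sets. Let $|\cdot|$ denote the measure $\MA(0)$, and let $P(u,v)$ be the largest $\omega$-psh function below $\min(u,v)$. For $\psi\in\PSH(X,\omega)$ with $\psi\le0$, put $P[\psi]=(\lim_{c\to+\infty}P(0,\psi+c))^*$. Then
\begin{equation}\label{eq: contact}
|\{\psi=0\}|\le\int_X\MA(\psi)\le|\{P[\psi]=0\}| .
\end{equation}
The first inequality holds because $\MA(\psi)=\MA(0)$ on $\{\psi=0\}$, by \cite{DT21}. The second holds because $\MA(P[\psi])$ has the same mass as $\MA(\psi)$ and is at most ${\bf 1}_{\{P[\psi]=0\}}\MA(0)$, by \cite{DDL18}.

\begin{lemma}\label{lem: contact}
For $u\in\cC$, let $m_u(s)=|\{P(0,u+s)=0\}|$. Then $-\cE(u)=\int_{\mathbb R}s\,dm_u(s)$.
\end{lemma}

\begin{proof}
Both sides are decreasing in $u$, and they change by the same amount when a constant is added to $u$. By uniform approximation we may thus assume that $u$ is a smooth K\"ahler potential. The geodesic $(u_t)$ from $0$ to $u$ is then $C^1$ \cite{Che00}, and $\cE(u)=\int_X\dot u_0\,\MA(0)$. By Kiselman's minimum principle, $P(0,u+s)=\inf_{t\in[0,1]}(u_t+ts)$; see \cite{DR16}. As $u_t$ is convex in $t$, this function vanishes exactly where $-\dot u_0\le s$. Hence $m_u$ is the distribution function of $-\dot u_0$.
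\end{proof}

The next two lemmas relate $\delta_{\supp\nu}$ to the functional $D_\gamma(\cdot\,;\nu)$. The first uses a Legendre transform as in \cite{RWN14}.

\begin{lemma}\label{lem: unstable}
If $\delta_{\supp\nu}<\gamma$, then $\inf_{u\in\cC}D_\gamma(u;\nu)=-\infty$.
\end{lemma}

\begin{proof}
Choose $\bv=(b_i\ord_{E_i})_i$ whose centers cover $\supp\nu$, with $\beta_\gamma(\bv)<0$. We may assume that all $E_i$ lie on one model $Y$, where $\sum E_i+K_{Y/X}$ has simple normal crossing support. Let $t\ge1$; the constants below do not depend on $t$. Consider the bounded $\omega$-psh function
\[
w=\bigl(\sup\{\psi-ts/\gamma\;:\;s\in\mathbb R,\ \psi\in\mathcal S_{\gamma,\bv}(s)\}\bigr)^* .
\]
By \eqref{eq: Schwarz}, on the open set $\{\|\sigma_{E_i}\|^2<2e^{-tb_i}\}$ each competitor satisfies
\[
\gamma\pi^*\psi-ts\le-t\gamma v_i(\psi)-ts+C\le-tA(v_i)+C .
\]
The same bound then holds there for $\gamma\pi^*w$. Approximating $w$ by a decreasing sequence in $\cC$ \cite{Dem92} and using Dini's argument, we find $u\in\cC$ with $u\ge w$ and
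\begin{equation}\label{eq: tube}
\gamma\pi^*u\le-tA(v_i)+C+1\quad\text{on }\{\|\sigma_{E_i}\|^2\le e^{-tb_i}\},\ \text{for all }i.
\end{equation}

If $\psi\in\mathcal S_{\gamma,\bv}(s)$, then $P[\psi]\in\mathcal S_{\gamma,\bv}(s)$ by semicontinuity of the $v_i$. Hence $P[\psi]\le P(0,u+ts/\gamma)$, and \eqref{eq: contact} gives $m_u(ts/\gamma)\ge\vol_{\gamma,\bv}(s)$. By Lemma \ref{lem: contact},
\[
-\gamma\cE(u)\le t\beta_\gamma(\bv).
\]

It remains to bound $B_{\gamma u}$ on the centers. Cover $E_i\cap\pi^{-1}(\supp\eta_a)$ by finitely many sets $\frac12\Delta$, where $\Delta\Subset\pi^{-1}(U_a)$ is a unit polydisc with coordinates $(z_1,z')$. We choose them so that $E_i=\{z_1=0\}$ and the Jacobian of $\pi$ is comparable to $z_1^{A(E_i)-1}M(z')$, with $M$ a monomial. For $h\in\mathcal O(U_a)$, the bound \eqref{eq: tube} and the submean inequality in $z_1$ give
\begin{align*}
\int_{U_a}|h|^2e^{-\gamma u-g_a}dV
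&\ge c_1e^{tA(v_i)}\int_{\Delta\cap\{|z_1|^2\le c_1e^{-tb_i}\}}|h\circ\pi|^2\,|z_1|^{2A(E_i)-2}|M|^2dV\\
&\ge c_2\int_{\Delta\cap E_i}|h\circ\pi|^2|M|^2dV(z')
\ \ge\ c_3\sup_{\frac12\Delta\cap E_i}|h\circ\pi|^2 .
\end{align*}
The last step follows by expanding $h\circ\pi$ in a power series. Thus $B_{\gamma u}\le C'$ on $\supp\nu$, and $D_\gamma(u;\nu)\le t\beta_\gamma(\bv)+\log C'$. We conclude by letting $t\to+\infty$.
\end{proof}

In the other direction we extract valuations from a diverging sequence of potentials. We use the method of \cite{BBJ21}, \cite{DZ24}, \cite{DZ26}, adapted so as to treat all concentration points simultaneously.

\begin{lemma}[Concentration]\label{lem: concentration}
Let $\gamma_j\to\gamma\in(0,\Gamma)$, and let $u_j\in\cC$ satisfy $\sup_Xu_j=0$ and $T_j:=-\cE(u_j)\to+\infty$. After passing to a subsequence, there is a closed set $Z$, either empty or with $\delta_Z\le\gamma$, which has the following properties.
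\begin{enumerate}
\item If $D_{\gamma_j}(u_j)$ is bounded from above, all cluster points of $(\mu_{\gamma_j,u_j})$ are supported on $Z$.
\item If $\nu_j\in\cP(X)$ and $D_{\gamma_j}(u_j;\nu_j)$ is bounded from above, all cluster points of $(\nu_j)$ are supported on $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
We proceed in three steps.

\smallskip
\emph{Step 1. Construction of $Z$.} For $s\ge0$ put $\psi_{j,s}=P(0,u_j+sT_j)$. These functions are increasing and concave in $s$, and $u_j\le\psi_{j,s}\le0$. In particular $\|\psi_{j,s'}-\psi_{j,s}\|_{L^1}\le C(s'-s)/s$ for $0<s<s'$. Along a subsequence, $\psi_{j,s}$ therefore converges in $L^1$ to some $\psi_s\in\PSH(X,\omega)$ for every $s>0$. The family $\psi_s\le0$ is again increasing and concave in $s$.

Convergence in measure gives $m(s):=|\{\psi_s=0\}|\ge\limsup_j|\{\psi_{j,s}=0\}|$. By Lemma \ref{lem: contact} and Fatou's lemma,
\begin{equation}\label{eq: mean}
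\int_0^\infty(1-m(s))\,ds\le1 .
\end{equation}
In particular $\psi_s\to0$ in $L^1$ as $s\to+\infty$. Let $c_x(\psi)$ be the supremum of all $c$ such that $e^{-c\psi}$ is integrable near $x$. We define the closed set
\[
Z=\{x\in X\;:\;c_x(\psi_s)\le\gamma\text{ for all }s\in(0,1)\}.
\]

\smallskip
\emph{Step 2. Proof of (1) and (2).} Let $x\notin Z$, and choose $s<1$ with $c_x(\psi_s)>\gamma$. By the semicontinuity theorem of Demailly and Koll\'ar \cite{DK01}, there is a neighborhood $U$ of $x$ such that $\int_Ue^{-\gamma_j\psi_{j,s}}d\mu_0\le C$ for large $j$. Since $u_j\ge\psi_{j,s}-sT_j$, we have
\[
\mu_{\gamma_j,u_j}(U)\le C\exp\bigl((s-1)\gamma_jT_j+D_{\gamma_j}(u_j)\bigr),
\]
which proves (1).

We may assume that $U\Subset\{\eta_a>0\}$ for some $a$. Let $\chi\in C_c^\infty(U)$ be equal to $1$ near the closure of a smaller neighborhood $U'$ of $x$. For $x'\in U'$, we solve $\bar\partial g=\bar\partial\chi$ on $U_a$ with H\"ormander's estimate for the psh weight $\gamma_j\psi_{j,s}+g_a+n\log|z-x'|^2$. Then $h=\chi-g$ is holomorphic, $h(x')=1$, and $\int_{U_a}|h|^2e^{-\gamma_j\psi_{j,s}-g_a}dV$ is bounded independently of $j$ and $x'$. Therefore $B_{\gamma_ju_j}\ge ce^{-s\gamma_jT_j}$ on $U'$, and
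\[
\nu_j(U')\le C\exp\bigl((s-1)\gamma_jT_j+D_{\gamma_j}(u_j;\nu_j)\bigr).
\]
This proves (2).

\smallskip
\emph{Step 3. The bound on $\delta_Z$.} Assume $Z\ne\emptyset$, and fix $\gamma<c<\gamma'<\gamma''$. Put
\[
\varepsilon=\frac\alpha2\left(\frac1{\gamma'}-\frac1{\gamma''}\right),
\]
and choose $s_0\in(1/2,1)$ with $s_0>1-\varepsilon$. Choose also $k>c$ so large that $ck/(k-c)\le\gamma'$.

Let $\mathfrak a$ be the multiplier ideal sheaf of $k\psi_{s_0}$, and let $H$ be the sum of the squared moduli of local generators of $\mathfrak a$. Locally, $He^{-k\psi_{s_0}}$ is integrable, and $\log H\ge k\psi_{s_0}-C$ by the Ohsawa-Takegoshi theorem \cite{Dem92}. If $x\in Z$, then
\[
e^{-c\psi_{s_0}}=H^{-c/k}\bigl(He^{-k\psi_{s_0}}\bigr)^{c/k}
\]
is not integrable near $x$. By H\"older's inequality, neither is $H^{-c/(k-c)}$. On a log resolution of $\mathfrak a$ we thus find finitely many prime divisors $E_i$, whose centers cover $Z$, such that
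\[
A(E_i)\le\frac{c}{k-c}\ord_{E_i}(\mathfrak a)\le\gamma'\ord_{E_i}(\psi_{s_0}).
\]

The function $\ell_i(s)=\ord_{E_i}(\psi_s)/A(E_i)$ is convex and nonincreasing on $(0,+\infty)$, and $\ell_i(s_0)\ge1/\gamma'$. It takes values in $[0,1/\alpha]$ by \eqref{eq: alpha}, and it tends to $0$ at infinity by semicontinuity. Any subgradient $-p_i$ at $s_0$ therefore satisfies $0<p_i\le2/\alpha$. Let $v_i$ be the multiple of $\ord_{E_i}$ with $A(v_i)=(\gamma''p_i)^{-1}$. For $s>0$ we get
\[
A(v_i)-\gamma''v_i(\psi_s)=\frac{1/\gamma''-\ell_i(s)}{p_i}\le\frac{1/\gamma''-1/\gamma'}{p_i}+s-s_0\le s-s_0-\varepsilon .
\]
By \eqref{eq: contact}, $\vol_{\gamma'',\bv}(s-s_0-\varepsilon)\ge m(s)$. Comparing means and using \eqref{eq: mean}, we obtain
\[
\beta_{\gamma''}(\bv)\le1-s_0-\varepsilon<0 .
\]
Thus $\delta_Z\le\gamma''$, and $\gamma''>\gamma$ was arbitrary.
\end{proof}

We record what these lemmas say about the low sublevel sets of $D_\gamma$.

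\begin{lemma}\label{lem: sublevel}
The set $\cB_\gamma$ is compact. For every open set $\cN\supset\cB_\gamma$ there is $L>0$ such that, for all $u\in\cC$ and $\nu\in\cP(X)$:
\begin{enumerate}
\item if $D_\gamma(u)\le-L$, then $\mu_{\gamma,u}\in\cN$;
\item if $D_\gamma(u;\nu)\le-L$, then the segment from $\nu$ to $\mu_{\gamma,u}$ lies in $\cN$.
\end{enumerate}
Moreover, $\inf_\cC D_\gamma$ is finite for $\gamma<\delta$ and is $-\infty$ for $\gamma>\delta$.
\end{lemma}

The last assertion is the theorem of \cite{Zha24}, \cite{DZ26}.

\begin{proof}
Let $\gamma_j\to\gamma$, $\sup_Xu_j=0$ and $D_{\gamma_j}(u_j;\nu_j)\to-\infty$. Then $D_{\gamma_j}(u_j)\to-\infty$ by \eqref{eq: D below}, and $\cE(u_j)\to-\infty$ by (S2). By Lemma \ref{lem: concentration}, along a subsequence $\nu_j$ and $\mu_{\gamma_j,u_j}$ converge to measures supported on one set $Z$ with $\delta_Z\le\gamma$. The segment between these limits lies in $\cB_\gamma$. Taking $\gamma_j=\gamma$, we obtain (2) by contradiction, and (1) is proved in the same way.

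If $\nu_j\in\cB_\gamma$ converges to $\nu$, take $\gamma_j>\gamma$ tending to $\gamma$. Lemma \ref{lem: unstable} provides $u_j$ as above, so $\nu\in\cB_\gamma$. This proves compactness.

For $\gamma<\delta$ we apply (1) with $\cN=\emptyset$. For $\gamma>\delta$ there is a point $x$ with $\delta_{\{x\}}<\gamma$, and we apply Lemma \ref{lem: unstable} and \eqref{eq: D below} to the Dirac mass at $x$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm: blowup}}
Choose $\Gamma>\sup_j\gamma_j$. Since $\|\varphi_j\|_\infty\to+\infty$, Ko{\l}odziej's estimate together with (S1) and (S2) shows that $\gamma>0$ and $\cE(\varphi_j)\to-\infty$. By Theorem \ref{thm: key}, $D_{\gamma_j}(\varphi_j)$ is bounded from above. As $\MA(\varphi_j)=\mu_{\gamma_j,\varphi_j}$, Lemma \ref{lem: concentration} gives $\delta_Z=\delta_{\supp\nu}\le\gamma$. In particular $Z\ne X$.

Passing to the limit in \eqref{eq: master}, we get
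\[
\limsup_jD_{\gamma_j}(\varphi_j)\le D_\gamma(u;\nu)+C,\qquad\forall u\in\cC .
\]
If $\delta_Z<\gamma$, Lemma \ref{lem: unstable} shows that the left-hand side is $-\infty$.

Finally, let $X$ be projective and $[\omega]=\sum a_ic_1(L_i)$ with $a_i\in\mathbb R$. The variety $X$ and the line bundles $L_i$ are defined over a countable algebraically closed field $k\subset\mathbb C$. The group ${\rm Aut}(\mathbb C/k)$ permutes the subvarieties of $X$ and the divisors over $X$. It preserves log discrepancies and dimensions of spaces of sections, hence also the volumes in \eqref{eq: vol}. Thus $\delta_Z$ is constant on its orbits. The Hilbert scheme of $X$ over $k$ has countably many scheme points. Two complex points above the same scheme point are conjugate, because $\mathbb C$ has infinite transcendence degree over $k$. There are therefore countably many orbits, and $\Sigma$ is countable. \qed

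\section{A priori estimates and uniqueness}\label{sect: unique}

We recall the duality between potentials and measures from \cite{Berm13}, \cite{BBEGZ19}. Let $\Ent(\mu\,|\,\mu')$ be the relative entropy, and write $\Ent(\mu)=\Ent(\mu\,|\,\mu_0)$. The energy of $\mu\in\cP(X)$ is
\[
\cE^*(\mu)=\sup_{u\in\cC}\left(\cE(u)-\int_Xu\,d\mu\right)\ge0 .
\]
If $\Ent(\mu)<+\infty$, there is a unique finite energy potential $\varphi_\mu$ with $\MA(\varphi_\mu)=\mu$ and $\sup_X\varphi_\mu=0$, and $\cE^*(\mu)=\cE(\varphi_\mu)-\int_X\varphi_\mu d\mu$. The sets $\{\Ent\le C\}$ are weakly compact. On each of them $\cE^*(\mu)$, $\cE(\varphi_\mu)$ and $\varphi_\mu\in L^1$ depend continuously on $\mu$; see \cite[Section 2]{BBEGZ19}.

The free energy is $F_\gamma=\Ent-\gamma\cE^*$. The function
\begin{equation}\label{eq: G}
G_\gamma(u,\mu)=\Ent(\mu)+\gamma\int_Xu\,d\mu-\gamma\cE(u)=D_\gamma(u)+\Ent(\mu\,|\,\mu_{\gamma,u})
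\end{equation}
is convex in each variable separately. Its minimum in $\mu$ is $D_\gamma(u)$, attained only at $\mu_{\gamma,u}$. Its infimum in $u$ is $F_\gamma(\mu)$, attained at $\varphi_\mu$. In particular $\inf F_\gamma=\inf_\cC D_\gamma$.

\subsection*{Proof of Theorem \ref{thm: first}}
Since $\delta_Z\ge\delta$ for all $Z$, Theorem \ref{thm: blowup} gives a uniform bound on the solutions with $\gamma\le\Gamma<\delta$. The higher order bounds follow as recalled in Section \ref{sect: energy}. This proves (1).

For (2), fix $\varepsilon\in(0,\delta)$ and $R>0$. Let $h\in C^1(\mathbb R)$ be concave, with $h(e)=(\delta+\varepsilon)e$ for $e\le R$ and $h'(e)=\delta-\varepsilon$ for $e\ge R+1$. By Lemma \ref{lem: sublevel}, $F_{\delta-\varepsilon/2}$ is bounded from below. Hence $\Ent-h(\cE^*)\ge c\Ent-C$ for some $c>0$, and this functional has a minimizer $\mu$ among measures of finite entropy.

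Put $\varphi=\varphi_\mu$, $\gamma=h'(\cE^*(\mu))\in[\delta-\varepsilon,\delta+\varepsilon]$ and $\mu'=\mu_{\gamma,\varphi}$. The measure $\mu'$ has finite entropy by (S2). For $\mu_s=(1-s)\mu+s\mu'$ we have
\[
\Ent(\mu_s)\le(1-s)\Ent(\mu)+s\Ent(\mu'),\qquad\cE^*(\mu_s)\ge\cE^*(\mu)-s\int_X\varphi\,d(\mu'-\mu).
\]
As $h$ is increasing and $\mu$ is a minimizer, letting $s\to0$ gives $G_\gamma(\varphi,\mu)\le G_\gamma(\varphi,\mu')$. By \eqref{eq: G} this forces $\mu=\mu'$, so $\varphi$ solves \eqref{eq: MF}.

Since $\inf F_{\delta+\varepsilon}=-\infty$, the minimum of $\Ent-h(\cE^*)$ tends to $-\infty$ as $R\to+\infty$. It follows that $\|\varphi\|_\infty\ge\cE^*(\mu)\to+\infty$. As $\varepsilon$ is arbitrary, (2) is proved. \qed

\subsection*{Proof of Corollary \ref{cor: unique}}
Consider the space of pairs $(\gamma,\varphi)$ solving \eqref{eq: MF}, and its projection to $\gamma$. Over $[0,\min(\delta,\gamma_*))$ this projection is a local homeomorphism by the implicit function theorem, and it is proper by Theorem \ref{thm: first}(1). It is thus a covering. The fiber over $0$ is one point by the Calabi-Yau theorem, so $\gamma_0\ge\min(\delta,\gamma_*)$.

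Over $[0,\gamma_0)$ the solutions form a single curve, continuous in $C^\infty(X)$. Theorem \ref{thm: first}(2) then gives $\gamma_0\le\delta$. Along this curve $\lambda_1-\gamma$ is positive at $0$ and never vanishes, so $\gamma_0\le\gamma_*$.

Assume now that $\Ric\mu_0\ge\kappa\omega$ with $0<\kappa<\delta$, and suppose that $\gamma_*\le\kappa$. By compactness there is a solution $\varphi$ with parameter $\gamma=\gamma_*$ and $\lambda_1(\varphi)\le\gamma$. The metric $\omega_\varphi=\omega+dd^c\varphi$ satisfies
\[
\Ric\omega_\varphi=\gamma\omega_\varphi+\eta,\qquad\eta=\Ric\mu_0-\gamma\omega\ge0,
\]
and this equation is equivalent to \eqref{eq: MF}. By the Bochner formula, the gradient of a first eigenfunction is a real holomorphic vector field lying in the kernel of $\eta$. Its flow preserves the closed form $\eta$, so it maps $\omega_\varphi$ to solutions of the same equation. Being a gradient flow, it concentrates their volume forms on the zero set of the field, a proper analytic subset. This contradicts Theorem \ref{thm: first}(1), so $\gamma_0>\kappa$.

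The last assertion follows, since uniform K-stability is equivalent to $\delta>1$ \cite{FO18}, \cite{BlJ20}. \qed

\section{Mean field equations beyond the stability threshold}\label{sect: existence}

We follow the min-max scheme of \cite{DJLW99}, \cite{DM08} and use Struwe's monotonicity argument \cite{Str88}. The Ricci iteration \cite{Rub08} takes the place of the gradient flow.

Let $\mathcal V$ be the convex set of probability measures with continuous positive density, with the uniform topology on densities. The map $\mu\mapsto\varphi_\mu$ is continuous from $\mathcal V$ to $\cC$ by Ko{\l}odziej's stability theorem; see \cite[Theorem 3.2]{LP25}. Hence $F_\gamma$ is continuous on $\mathcal V$, and so is
\[
\Theta_\gamma:\mathcal V\to\mathcal V,\qquad\Theta_\gamma\mu=\mu_{\gamma,\varphi_\mu}.
\]
The properties of $G_\gamma$ give, for $\mu\in\mathcal V$, $u\in\cC$ and $s\in[0,1]$,
\begin{gather}
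F_\gamma(\mu_{\gamma,u})\le D_\gamma(u),\qquad D_\gamma(\varphi_\mu)=F_\gamma(\mu)-\Ent(\mu\,|\,\Theta_\gamma\mu),\label{eq: descent}\\
F_\gamma((1-s)\mu+s\Theta_\gamma\mu)\le F_\gamma(\mu),\qquad D_\gamma((1-s)u+s\varphi_{\mu_{\gamma,u}})\le D_\gamma(u).\label{eq: segments}
\end{gather}

\begin{lemma}[Test potentials]\label{lem: test}
If $\gamma\notin\Sigma$ and $L>0$, there is a continuous map $\nu\mapsto u_\nu$ from $\cB_\gamma$ to $\cC$ with $D_\gamma(u_\nu;\nu)<-L$.
\end{lemma}

\begin{proof}
Every $\nu\in\cB_\gamma$ has $\delta_{\supp\nu}<\gamma$. By Lemma \ref{lem: unstable} and compactness, there are $u_1,\dots,u_l\in\cC$ such that the open sets $O_i=\{\nu:D_\gamma(u_i;\nu)<-L\}$ cover $\cB_\gamma$. Choose continuous functions $\tau_i:\cB_\gamma\to[0,1]$, vanishing outside $O_i$, with $\max_i\tau_i=1$.

Put $w_1(\nu)=u_1$, and let $w_i(\nu)$ be the point at time $\tau_i(\nu)$ on the geodesic from $w_{i-1}(\nu)$ to $u_i$. If $\tau_i(\nu)=1$, then $w_i(\nu)=u_i$ lies in the set $\{D_\gamma(\cdot\,;\nu)<-L\}$. This set is geodesically convex, so it contains all later points $w_k(\nu)$. We take $u_\nu=w_l(\nu)$.
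\end{proof}

\subsection*{Proof of Theorem \ref{thm: existence}}
The compact sets $\cB_{\gamma'}$, $\gamma'>\delta$, are nonempty and nested, so their intersection $\cB_\delta$ is nonempty. If $\cB_\gamma$ is empty, we thus have $\gamma<\delta$. The minimization in the proof of Theorem \ref{thm: first}, with $h(e)=\gamma e$, then gives a solution.

Assume now that $K=\cB_\gamma$ is nonempty and is not contractible in an open neighborhood $\cN$. Let $L$ be given by Lemma \ref{lem: sublevel}. By Lemma \ref{lem: test} and \eqref{eq: D below}, there is a continuous family $(u_\nu)_{\nu\in K}$ such that both $D_\gamma(u_\nu;\nu)$ and $D_\gamma(u_\nu)$ are less than $-L-1$. Set $\iota(\nu)=\mu_{\gamma,u_\nu}$, so that $F_\gamma\circ\iota<-L-1$. For $0<\gamma'\le\gamma$ define
\[
c(\gamma')=\inf_g\max_{\hat K}F_{\gamma'}\circ g ,
\]
where $\hat K$ is the cone over $K$, and $g:\hat K\to\mathcal V$ runs over the continuous extensions of $\iota$. Such extensions exist because $\mathcal V$ is convex.

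We claim that $c(\gamma)\ge-L$. Otherwise $F_\gamma\circ g<-L$ for some $g$. By \eqref{eq: descent} and Lemma \ref{lem: sublevel}(1), the map $\Theta_\gamma\circ g$ takes values in $\cN$, so $\Theta_\gamma\circ\iota$ is null-homotopic in $\cN$. By \eqref{eq: segments} and the same lemma, the measures $\mu_{\gamma,(1-s)u_\nu+s\varphi_{\iota(\nu)}}$ form a homotopy in $\cN$ from $\iota$ to $\Theta_\gamma\circ\iota$. By Lemma \ref{lem: sublevel}(2), $\iota$ is homotopic in $\cN$ to the inclusion of $K$. This contradicts the choice of $\cN$ and proves the claim.

Since $\cE^*\ge0$, the function $c$ is nonincreasing, hence differentiable almost everywhere. Let $\gamma'<\gamma$ be a point of differentiability, so close to $\gamma$ that
\[
\max_KF_{\gamma'}\circ\iota<-L\le c(\gamma').
\]
For small $\varepsilon>0$, choose $g$ with $\max F_{\gamma'-\varepsilon}\circ g\le c(\gamma')+C\varepsilon$, where $C$ is independent of $\varepsilon$. Attaching to $\Theta_{\gamma'}\circ g$ the linear homotopy from $\iota$ to $\Theta_{\gamma'}\circ\iota$ gives another extension of $\iota$. On the attached part $F_{\gamma'}<-L$, by \eqref{eq: segments}. Thus the image of $g$ contains a measure $\mu_\varepsilon$ with $F_{\gamma'}(\Theta_{\gamma'}\mu_\varepsilon)\ge c(\gamma')$. By \eqref{eq: descent},
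\[
c(\gamma')\le D_{\gamma'}(\varphi_{\mu_\varepsilon})=F_{\gamma'-\varepsilon}(\mu_\varepsilon)-\varepsilon\cE^*(\mu_\varepsilon)-\Ent(\mu_\varepsilon\,|\,\Theta_{\gamma'}\mu_\varepsilon).
\]
It follows that $\cE^*(\mu_\varepsilon)\le C$, that $\Ent(\mu_\varepsilon\,|\,\Theta_{\gamma'}\mu_\varepsilon)\le C\varepsilon$, and that $\Ent(\mu_\varepsilon)$ is bounded.

Along a sequence $\varepsilon\to0$, the measures $\mu_\varepsilon$ converge to some $\mu$, and $\varphi_{\mu_\varepsilon}\to\varphi_\mu$ in $L^1$ with convergence of the energies. By (S2), $e^{-\gamma'\varphi_{\mu_\varepsilon}}\to e^{-\gamma'\varphi_\mu}$ in $L^1$. Pinsker's inequality then gives $\mu=\mu_{\gamma',\varphi_\mu}$. So $\varphi_\mu$ solves \eqref{eq: MF} with parameter $\gamma'$, and $D_{\gamma'}(\varphi_\mu)\ge-L$.

We finally let $\gamma'\to\gamma$. Since $\gamma\notin\Sigma$, Theorem \ref{thm: blowup} shows that these solutions stay bounded. A subsequence converges smoothly to a solution with parameter $\gamma$. \qed

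\subsection*{Proof of Corollary \ref{cor: examples}}
Every \v Cech cohomology class of $K=\cB_\gamma$ extends to a neighborhood of $K$. The hypothesis of Theorem \ref{thm: existence} therefore holds unless $K$ has the rational \v Cech cohomology of a point.

(1) Suppose that $K$ has the cohomology of a point. It is invariant under translations, and it does not contain the Haar measure. By compactness, there are nontrivial characters $\chi_1,\dots,\chi_M$ of $X\simeq(S^1)^{2n}$ such that $\nu\mapsto(\int\chi_i\,d\nu)_i$ maps $K$ equivariantly into $\mathbb C^M\setminus\{0\}$.

Consider the principal $X$-bundle $W=(S^{2M+1})^{2n}\to Q=(\mathbb P^M)^{2n}$. The characters define a vector bundle on $Q$. Its Euler class is a product of $M$ nonzero linear forms in the ring
\[
H^*(Q,\mathbb Q)=\mathbb Q[x_1,\dots,x_{2n}]/(x_1^{M+1},\dots,x_{2n}^{M+1}),
\]
so it is nonzero. By the Vietoris-Begle theorem, the projection $W\times_XK\to Q$ induces an isomorphism in cohomology. But the equivariant map above gives a nowhere vanishing section of the pulled back bundle, a contradiction.

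(2) It is well known that $\delta=n+1$, and a hyperplane has $A/S=n+1$. Hence $\delta_Z=n+1$ whenever $Z$ lies in a hyperplane. Any other $Z$ contains, in suitable coordinates, the set $Z_0=\{e_0,\dots,e_n\}$ of coordinate points. We claim that $\delta_{Z_0}=\gamma_2$.

It suffices to consider families $\bv=(v_0,\dots,v_n)$, possibly with repetitions, such that the center of $v_i$ contains $e_i$. Filter the homogeneous polynomials of degree $k$ by the values of
\[
\lambda(P)=\max_i\bigl(A(v_i)-\gamma v_i(P)/k\bigr).
\]
By \eqref{eq: vol}, $\beta_\gamma(\bv)$ is the limit, as $k\to+\infty$, of the average of $\lambda$ over a basis adapted to this filtration. Two filtrations always have a common adapted basis. We can thus choose such a basis $(P_{\mathbf a})_{|\mathbf a|=k}$ in which $P_{\mathbf a}$ has lexicographic leading monomial $z^{\mathbf a}$.

Partition the exponents into sets $I_0,\dots,I_n$ so that $a_i=\max_la_l$ for $\mathbf a\in I_i$. The mean of $\max_ly_l$ over the simplex $\{y_l\ge0,\ \sum y_l=1\}$ is $(1+\frac12+\dots+\frac1{n+1})/(n+1)$. By symmetry,
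\[
\sum_{\mathbf a\in I_i}a_l=k\,\#I_i\,\bigl(\gamma_2^{-1}+o(1)\bigr),\qquad l\ne i .
\]
The product $\prod_{\mathbf a\in I_i}P_{\mathbf a}$ degenerates to its leading monomial under a diagonal one-parameter group, which fixes $e_i$. By semicontinuity \cite{DK01}, its log canonical threshold at $e_i$ is at least that of this monomial. Therefore
\[
\sum_{\mathbf a\in I_i}v_i(P_{\mathbf a})\le A(v_i)\,k\,\#I_i\,\bigl(\gamma_2^{-1}+o(1)\bigr).
\]
Using $\lambda(P_{\mathbf a})\ge A(v_i)-\gamma v_i(P_{\mathbf a})/k$ on $I_i$ and summing, we get $\beta_\gamma(\bv)\ge0$ for $\gamma\le\gamma_2$. For $v_i=\ord_{e_i}$ the monomials form an adapted basis, and $\beta_\gamma(\bv)=n(1-\gamma/\gamma_2)$. This proves the claim.

For $\gamma<n+1$ the set $K$ is empty. For $n+1<\gamma<\gamma_2$ we have $\gamma\notin\Sigma$, and $K$ consists of the measures supported on a hyperplane. The map $\nu\mapsto\int zz^*|z|^{-2}d\nu$ sends $K$ onto the boundary of the convex body of semipositive Hermitian matrices of trace one, and its fibers are convex. By the Vietoris-Begle theorem, $K$ has the cohomology of the sphere $S^{n^2+2n-1}$, and Theorem \ref{thm: existence} applies. \qed

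\end{document}
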